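# Boosted Domain Walls as Minimizers of Energy and the Limit to Kaigorodov Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The charged Carter–Novotný–Horský space is a boosted charged black domain wall in anti-de Sitter space, and it obeys a first law of thermodynamics. We show that in four dimensions it obeys a global minimum principle. Among maximal Einstein–Maxwell initial data with a toroidal end and periodic spin structure, it has the least energy for given momentum, charge and horizon area. No symmetry of the data is assumed, and every velocity below that of light is covered. The resulting Penrose inequality with momentum and charge is sharp. It also settles the ultrarelativistic limit for such data: the Kaigorodov space is a limit of regular black walls, but the charges of its charged generalization cannot be approached by any sequence of regular data.

## 1. Introduction

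In the AdS/CFT correspondence a black domain wall, or planar black hole, describes a thermal state of the boundary field theory [1]. A boost of the wall gives the Carter–Novotný–Horský (CNH) space, and an infinite boost gives the Kaigorodov space [2]. Cvetič, Lü and Pope [3] proposed that the latter describes the field theory in an infinite-momentum frame.

Cai [4] extended both spaces to Einstein–Maxwell theory. He obtained a first law for the charged CNH space and conjectured that the charged Kaigorodov space is dual to an infinitely boosted state with R-charge. The boosted walls and their thermodynamics also appear in [5]. The charged Kaigorodov space is supersymmetric [6], and the neutral one is the starting point of the recent null fluid/gravity correspondence [7].

A first law only compares neighbouring solutions. If a boosted wall represents thermal equilibrium, it should have the least energy among all configurations with the same momentum, charge and entropy. This is a Penrose inequality [8]. For toroidal infinity, Chruściel, Maerten and Tod [9] proved that the energy is at least the modulus of the momentum; see [10] for later spinorial bounds. The sharp inequality with area and charge, but without momentum, was proposed in [11]. Alaee, Hung and Khuri [12] proved an area bound whose constant depends on the data. For spherical infinity, sharp bounds of the mass by the area alone have been announced in [13]. We know of no earlier sharp inequality that includes the momentum of the wall and assumes no symmetry.

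In this note we prove such an inequality in four dimensions and apply it to the ultrarelativistic limit. The proof is a nonlinear version of Witten's argument, with boundary conditions of the type used for black holes in [14]. Mass terms depending on a scalar field were used in [15], and comparison with a model solution at equal lapse is familiar from static uniqueness theory [16]. Here the mass term depends on the norm of the spinor itself. The spinor also supplies a shift vector, which takes the place of a Killing field. We set $G=l=1$.

## 2. Boosted Charged Domain Wall

The static wall is

$$
ds^2=-f\,dt^2+\frac{dr^2}{f}+r^2(dx^2+dy^2),\qquad \mathcal A=-\frac qr\,dt,\qquad f=r^2-\frac mr+\frac{q^2}{r^2}. \tag{2.1}
$$

If it has a horizon, the outer radius $r_+$ and surface gravity $\kappa$ satisfy

$$
m=r_+^3+\frac{q^2}{r_+},\qquad \kappa=\frac{3r_+^4-q^2}{2r_+^3}\ge0 .
$$

Substitute $t\to\gamma(t-vx)$ and $x\to\gamma(x-vt)$, where $0\le v<1$ and $\gamma=(1-v^2)^{-1/2}$. Then compactify $(x,y)$ to a flat torus $\mathbb T$ of area $V$. This gives the charged CNH space. For $r>r_+$ define

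$$
s=\frac{\sqrt f}{r},\quad \theta=\frac rs\frac{ds}{dr},\quad w=vs,\quad u=1-w^2,\quad N=\frac{rs}{\sqrt u},\quad \phi=\frac q{r_+}-\frac qr. \tag{2.2}
$$

The slice $t=\text{const}$ is maximal, with metric $dr^2/f+\gamma^2ur^2dx^2+r^2dy^2$. The horizon generator has lapse $N$ and shift $wN$ along $x$. In an orthonormal frame the extrinsic curvature has only an $rx$ component $K_0$. This component, the radial electric field and the mean curvature of the tori $r=\text{const}$ are

$$
K_0=-\frac{ws\theta}{u},\qquad E_0=\frac{q}{r^2\sqrt u},\qquad H_0=s\Big(2-\frac{w^2\theta}{u}\Big). \tag{2.3}
$$

The energy, momentum, charge and horizon area are

$$
M=\frac{mV}{16\pi}(3\gamma^2-1),\quad P=\frac{3mV}{16\pi}\gamma^2v,\quad Q=\frac{\gamma qV}{4\pi},\quad A=\gamma r_+^2V. \tag{2.4}
$$

These are the Hamiltonian charges, as in [5]. Unlike the densities quoted in [4], $M$ and $P$ include the contribution of the pressure. The entropy is $S=A/4$, the temperature is $T=\kappa/2\pi\gamma$ and the potential is $\Phi=q/\gamma r_+$. They satisfy

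$$
M-vP-TS-\Phi Q=-\frac{mV}{16\pi}. \tag{2.5}
$$

We will need some properties of the functions (2.2). Differentiating $s^2$ gives

$$
2s^2\theta=3(1-s^2)-\frac{q^2}{r^4}. \tag{2.6}
$$

Put $z=r_+/r$, $k=q^2/r_+^4$ and $c=(3-k)/2\ge 0$. Then

$$
s^2=(1-z)(1+z+z^2-kz^3),\qquad j\equiv s^2\theta=z^3[2k(1-z)+c]>0,
$$

so $s$ increases from $0$ to $1$. Multiplying out gives

$$
j(s^2+j)-2kz^4s^2=z^3\big[2k(1-z)^2(1-z^2)+c(s^2+cz^3)\big]\ge0,
$$

and therefore

$$
\frac{2q^2}{r^4}\le s^2\theta(1+\theta). \tag{2.7}
$$

Since $u\ge1-s^2$, equation (2.6) also gives $w^2\theta/u\le3/2$. Thus $H_0>0$, so the horizon has the least area among the surfaces enclosing it. Moreover,

$$
\lambda\equiv\frac{\theta}{u+\theta}\in(0,1),\qquad (1+w^2)\lambda\le\frac{3(1+w^2)}{3+2w^2}\le\frac65. \tag{2.8}
$$

We have $d\log N/d\log r=1/(1-\lambda)$, so $N$ increases from $0$ to $\infty$. **From now on all wall quantities are regarded as functions of $N$, and a prime denotes $d/dN$.** Define

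$$
\eta_0=\frac{s}{1-\lambda},\qquad F=s(3+\theta),\qquad G=2(F-s). \tag{2.9}
$$

Using $N\eta_0\,d/dN=sr\,d/dr$ and (2.6), one finds

$$
Nw'=wu\lambda,\qquad \phi'\eta_0=uE_0,\qquad NG'\eta_0=\frac{4q^2}{r^4}-2s^2\theta(1+\theta). \tag{2.10}
$$

Also $\theta(1-\lambda)=u\lambda$ and $(1+\theta)(1-\lambda)=1-w^2\lambda$. Hence (2.7) implies

$$
\Pi\equiv\frac{\phi'^2}{u}=\frac{q^2}{r^4\eta_0^2}\le\frac12u\lambda(1-w^2\lambda). \tag{2.11}
$$

Suppose $\kappa>0$. Then $r$ is a smooth function of $N^2$ near the horizon, and $s,w,\phi$ are smooth up to $N=0$, with

$$
s,w=O(N),\qquad \phi=O(N^2),\qquad N\eta_0=\kappa+O(N^2),\qquad NF=\kappa+O(N^2). \tag{2.12}
$$

As $N\to\infty$ we have $F\to3$ and

$$
G=4+\frac{m\gamma^3}{N^3}+O(N^{-4}),\qquad w=v+O(N^{-3}),\qquad \phi=\frac q{r_+}+O(N^{-1}). \tag{2.13}
$$

These expansions may be differentiated.

## 3. General Initial Data and the Thermodynamic Inequality

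Let $(\Sigma,g)$ be a smooth, connected, oriented, complete Riemannian three-manifold, with extrinsic curvature $K_{ij}=\nabla_in_j$ and electric and magnetic fields $E,B$. We call the data *regular* if the following hold.

1. We have $\operatorname{tr}K=0$, $\operatorname{div}E=0$ and
$$
R+6-|K|^2-2|E|^2-2|B|^2\ \ge\ 2\,|\operatorname{div}K+2E\times B|. \tag{3.1}
$$
These follow from the Einstein–Maxwell constraints on a maximal slice, allowing neutral matter that obeys the dominant energy condition.

2. There is a distinguished end $[\rho_0,\infty)\times\mathbb T$ with background metric $b=d\rho^2/\rho^2+\rho^2(dx^2+dy^2)$. There $g-b$, its first two covariant derivatives and $K$ have $b$-norm $O(\rho^{-\alpha})$, for some $\alpha>3/2$.

3. The rest of $\Sigma$ has bounded geometry: $g$, $g^{-1}$ and two derivatives of $g$ are uniformly bounded in charts of uniform size. The fields $K$ and $E$ are bounded on $\Sigma$. The boundary, if present, is compact and both of its null expansions vanish.

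4. $\Sigma$ has a spin structure that is periodic on $\mathbb T$.

Further ends, for example AdS or cylindrical ones, are allowed. The last condition is the one in [9], and it excludes the AdS soliton, which has negative energy.

Let $S_\rho$ be the coordinate torus, with outward unit normal $\nu$ and mean curvature $H$. The usual charges are

$$
M=\lim_{\rho\to\infty}\frac{\rho}{8\pi}\int_{S_\rho}(2-H),\qquad P_a=-\lim_{\rho\to\infty}\frac1{8\pi}\int_{S_\rho}K(\nu,\partial_a),\qquad Q=\frac1{4\pi}\int_{S_\rho}E\cdot\nu, \tag{3.2}
$$

where $a=x,y$, and we assume that the limits exist. Let $A$ be the infimum of the areas of closed surfaces that separate the distinguished infinity from the boundary and from all other ends. If there are no other ends and the boundary is outer area-minimizing, $A$ is the area of the boundary. The slices of Section 2 are regular data, and for them these definitions give (2.4).

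**Theorem.** *Take any boosted wall with a horizon, with parameters $m,T,\Phi$ and velocity vector $\vec v$, $|\vec v|<1$. Then all regular data satisfy*

$$
M-\vec v\cdot\vec P-\frac{TA}{4}-\Phi Q\ \ge\ -\frac{mV}{16\pi}. \tag{3.3}
$$

*Equality holds for the wall itself.*

The last statement is (2.5). The rest of this section proves (3.3). We take $\vec v$ along the positive $x$ axis. We also assume $\kappa>0$, since the extremal case follows by continuity in $q$.

### The spinor

If $\Sigma$ has a boundary, we first double it. The mirror copy carries the reflected metric and magnetic two-form, and minus the reflected $K$ and $E$. Condition 1 then holds on both halves. On the junction the mean curvature vanishes, and so does the normal-normal component of $K$. The normal components of $K$ and $E$ are therefore continuous. In Gaussian coordinates, and in a frame parallel along the normal geodesics, the Dirac operator has Lipschitz coefficients. This suffices for the $H^2$ estimates below.

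In three dimensions spinors are quaternions, with Clifford multiplication acting on the left. Right multiplication gives two parallel, orthogonal, anticommuting complex structures $I,J$, which commute with Clifford multiplication. Using the real inner product, define

$$
N=|\psi|^2,\qquad X_i=\langle Ie_i\cdot\psi,\psi\rangle,\qquad Y_i=\langle Je_i\cdot\psi,\psi\rangle. \tag{3.4}
$$

The vectors $X,Y$ are orthogonal and have length $N$. Conversely, such a pair determines $\psi$ up to sign. We evaluate all the wall functions at $N=|\psi|^2$.

Fix a large $\rho$, and let $\Sigma_\rho$ be the manifold with the part beyond $S_\rho$ removed. By condition 4 there is a spinor $\psi_0$ on $S_\rho$ with

$$
|\psi_0|^2=N_0\equiv\gamma\rho,\qquad X=N_0\nu,\qquad Y=N_0\,\partial_x/|\partial_x|.
$$

Let $\pi_\pm$ be the projections onto the $\pm1$ eigenspaces of $I\nu\cdot$, so that $\pi_+\psi_0=\psi_0$. For small $\epsilon>0$ put $F_\epsilon(N)=F(\max(N,\epsilon))$. We claim that

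$$
D\psi=-\tfrac12F_\epsilon(|\psi|^2)\,I\psi\ \text{ on }\Sigma_\rho,\qquad \pi_+\psi=\psi_0\ \text{ on }S_\rho \tag{3.5}
$$

has a solution in $H^2(\Sigma_\rho)$ that is continuous and tends to zero at infinity.

To see this, take a compact smooth domain $\Omega\subset\Sigma_\rho$ with $S_\rho\subset\partial\Omega$. On the rest of $\partial\Omega$ impose $\pi_+\psi=0$, using the outward normal. First replace $F_\epsilon(|\psi|^2)$ by a given measurable function $h$ that lies between the positive constants $\inf F_\epsilon$ and $\sup F_\epsilon$. The symbol of the boundary Dirac operator interchanges the two eigenspaces. Such a boundary condition is elliptic: the problem is Fredholm and the usual Sobolev estimates hold up to the boundary [17].

The equation gives $\operatorname{div}X=hN$, so

$$
\int_\Omega hN=\int_{\partial\Omega}\big(|\pi_+\psi|^2-|\pi_-\psi|^2\big)\le\int_{S_\rho}N_0. \tag{3.6}
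$$

The same identity shows that the homogeneous problem has only the zero solution. So does its adjoint, in which $h\to-h$ and $\pi_+\leftrightarrow\pi_-$. The linear problem is therefore uniquely solvable, with an $H^1$ bound independent of $h$.

Now send $\tilde\psi\in L^2(\Omega)$ to the solution with $h=F_\epsilon(|\tilde\psi|^2)$. This map has relatively compact image, and it is continuous by uniqueness. Schauder's theorem gives a fixed point.

The map $\psi\mapsto F_\epsilon(|\psi|^2)\psi$ is globally Lipschitz. Hence the $H^2$ norm of $\psi$ on each unit ball is controlled by its $L^2$ norm on a larger ball and by the boundary data. By condition 3 these estimates are uniform, and the bound (3.6) is independent of $\Omega$. Exhausting $\Sigma_\rho$ and using $H^2\subset C^0$ proves the claim.

### A vector field with nonnegative divergence

Define

$$
Z=2\nabla N-2sX+2w\,K(Y)-4\phi E. \tag{3.7}
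$$

This field is integrable on $\Sigma_\rho$. Its normal component has no jump at a doubling junction, so its divergence may be computed almost everywhere. The Lichnerowicz formula and (3.5) give

$$
2\Delta N=4|\nabla\psi|^2+(R+F_\epsilon^2)N+2X\cdot\nabla F_\epsilon .
$$

Together with $\operatorname{div}X=F_\epsilon N$, this yields

$$
\begin{aligned}
\operatorname{div}Z={}&4|\nabla\psi|^2+(R+F_\epsilon^2-2sF_\epsilon)N+2(F_\epsilon'-s')X\cdot\nabla N\\
&+2wK^{ij}\nabla_iY_j+2w'K(\nabla N,Y)+2w\,Y\cdot\operatorname{div}K-4\phi'E\cdot\nabla N .
\end{aligned} \tag{3.8}
$$

Where $N>0$, choose an orthonormal frame with $X=Ne_1$ and $Y=Ne_2$. Using $w<1$ in (3.1) and completing the square in $B$, we get

$$
R+2w\,e_2\cdot\operatorname{div}K\ge-6+|K|^2+2|E|^2-2w^2|E\times e_2|^2. \tag{3.9}
$$

Consider first the region $N<\epsilon$. There $F_\epsilon$ is a constant, asymptotic to $\kappa/\epsilon$, and $sF_\epsilon$ is bounded. Therefore

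$$
\operatorname{div}Z\ge4|\nabla\psi|^2-C|\psi||\nabla\psi|+(F_\epsilon^2-C)N,
$$

with $C$ independent of $\epsilon$. This is nonnegative for small $\epsilon$.

In the region $N\ge\epsilon$ put

$$
\xi_i=2\nabla_i\psi+wJK(e_i)\cdot\psi-\tfrac13FIe_i\cdot\psi .
$$

Equation (3.5) and $\operatorname{tr}K=0$ imply $\sum_ie_i\cdot\xi_i=0$. Expanding the square then gives

$$
4|\nabla\psi|^2+2wK^{ij}\nabla_iY_j=|\xi|^2+\tfrac13F^2N-w^2|K|^2N.
$$

The same relation shows that, in any orthonormal frame, each $|\xi_i|^2$ is at most twice the sum of the other two. Choosing one frame vector along the covector $\langle\xi_i,\psi\rangle$ gives the refined Kato inequality [18],

$$
|\xi|^2\ge\frac{3}{2N}\,\big|\langle\xi,\psi\rangle\big|^2=\frac32N\,\big|\eta+wK(e_2)-\tfrac13Fe_1\big|^2,\qquad \eta\equiv\nabla\log N .
$$

Inserting these relations and (3.9) into (3.8), we obtain $\operatorname{div}Z\ge N\mathcal Q$, where

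$$
\begin{aligned}
\mathcal Q={}&\tfrac32\big|\eta+wK(e_2)-\tfrac13Fe_1\big|^2+u|K|^2+2wu\lambda K(\eta,e_2)+NG'\eta_1\\
&+2|E|^2-2w^2|E\times e_2|^2-4\phi'E\cdot\eta+\tfrac43F^2-2sF-6 .
\end{aligned} \tag{3.10}
$$

For fixed $N$ this is a quadratic polynomial in $\eta$, $E$ and the tracefree tensor $K$. We show that its minimum is zero, attained at the wall values

$$
\eta_1=\eta_0,\qquad K_{12}=K_0,\qquad E_1=E_0,
$$

with all other independent components zero.

The triples $(\eta_i,K_{i2},E_i)$, $i=1,2,3$, do not couple to one another, and linear terms occur only for $i=1$. At the wall values,

$$
\eta_0+wK_0=s(1+\theta),\qquad \eta_0+wK_0-\tfrac13F=\tfrac23s\theta,\qquad u\lambda\eta_0=s\theta .
$$

With (2.10) it follows that at this point

$$
\begin{aligned}
\partial\mathcal Q/\partial K_{12}&=2ws\theta-4ws\theta+2ws\theta=0,\\
\partial\mathcal Q/\partial E_1&=4uE_0-4\phi'\eta_0=0,\\
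\eta_0\,\partial\mathcal Q/\partial\eta_1&=2s^2\theta(1+\theta)+NG'\eta_0-4q^2/r^4=0 .
\end{aligned}
$$

The value there is $\mathcal Q=s^2(6+4\theta)+2q^2/r^4-6$, which vanishes by (2.6).

It remains to check that the quadratic part is positive. Minimize over $E$, and use $K_{11}^2+K_{33}^2\ge K_{22}^2/2$. For $i=1,3$ and for $i=2$ respectively, the remaining forms in $(\eta_i,K_{i2})$ have matrices

$$
\mathsf M_\perp=\begin{pmatrix}\frac32-2\Pi&w(\frac32+u\lambda)\\ w(\frac32+u\lambda)&2-\frac12w^2\end{pmatrix},\qquad
\mathsf M_\parallel=\begin{pmatrix}\frac32-2u\Pi&w(\frac32+u\lambda)\\ w(\frac32+u\lambda)&\frac32\end{pmatrix}.
$$

By (2.11), together with $\lambda<1$ and $1-w^2\lambda\ge u$,

$$
\begin{aligned}
\det\mathsf M_\perp&=3u(1-w^2\lambda)-w^2u^2\lambda^2-(4-w^2)\Pi\\
&\ge u\big[(1-w^2\lambda)(1+\tfrac12w^2)-w^2u\big]\ \ge\ u^2(1-\tfrac12w^2)>0 .
\end{aligned}
$$

By (2.11) and (2.8),

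$$
\det\mathsf M_\parallel=u\big[\tfrac94-3\Pi-3w^2\lambda-w^2u\lambda^2\big]\ge u\big[\tfrac94-\tfrac32(1+w^2)\lambda\big]\ge\tfrac9{20}u>0 .
$$

Both matrices are thus positive definite for every $v<1$, and $\operatorname{div}Z\ge0$ throughout $\Sigma_\rho$.

As $N\to0$ we have $w,\Pi\to0$, so both matrices become diagonal with first entry $3/2$. Hence for sufficiently small $\epsilon_1$, independently of $\epsilon$,

$$
\operatorname{div}Z\ge N|\eta-\eta_0e_1|^2\ge\frac{(|\nabla N|-N\eta_0)^2}{N}\qquad\text{where }\epsilon<N<\epsilon_1. \tag{3.11}
$$

### The area term

Let $0<\delta<1$. Define $\chi=(N/\epsilon_1)^\delta$ for $\epsilon\le N\le\epsilon_1$, and extend it as a continuous function of $N$ that is constant on either side of this interval. On $S_\rho$ we have $N\ge N_0$, so $\chi=1$.

In the region $\epsilon<N<\epsilon_1$, equation (2.12) gives $Z\cdot\nabla N\ge2|\nabla N|^2-CN^2|\nabla N|$. With (3.11),

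$$
\operatorname{div}(\chi Z)\ge\chi'\Big[2|\nabla N|^2+\delta^{-1}(|\nabla N|-N\eta_0)^2-CN^2|\nabla N|\Big].
$$

For $a_1,a_2\ge0$ one has $2a_1^2+\delta^{-1}(a_1-a_2)^2\ge(2-\delta)a_1a_2$. This is clear for $a_1\ge a_2$, and for $a_1<a_2$ it follows by completing the square in $a_2-a_1$. Using (2.12) again, and enlarging $C$, we conclude that

$$
\operatorname{div}(\chi Z)\ge(2-\delta)(\kappa-C\epsilon_1^2)\,|\nabla\chi| \tag{3.12}
$$

almost everywhere on $\Sigma_\rho$. Outside the transition region this is just $\operatorname{div}Z\ge0$.

Since $\psi\to0$ at infinity, $\chi$ equals $(\epsilon/\epsilon_1)^\delta$ outside a compact subset of $\Sigma_\rho$. Its intermediate level sets separate $S_\rho$ from the other ends. Smoothing and the coarea formula give

$$
\int|\nabla\chi|\ge\big[1-(\epsilon/\epsilon_1)^\delta\big]A .
$$

If the manifold was doubled, with reflection $\iota$, apply this argument on the original half to $(\chi-\chi\circ\iota)_+$. That function vanishes on the boundary, and its total variation is at most that of $\chi$ on the double.

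Now integrate (3.12). The other ends contribute no flux, because $Z$ is integrable and the manifold is complete. Thus

$$
\int_{S_\rho}Z\cdot\nu\ \ge\ (2-\delta)(\kappa-C\epsilon_1^2)\big[1-(\epsilon/\epsilon_1)^\delta\big]A. \tag{3.13}
$$

### The flux at infinity

Let $\mathcal D=\nabla_\nu+\nu\cdot D+H/2$ be the Dirac operator of $S_\rho$. It is formally self-adjoint and anticommutes with $I\nu\cdot$. Equation (3.5) gives

$$
Z\cdot\nu=4\langle\mathcal D\psi,\psi\rangle-2HN+G\,X\cdot\nu+2wK(Y,\nu)-4\phi\,E\cdot\nu. \tag{3.14}
$$

Write $\psi=\psi_0+\psi_1$, with $\psi_1=\pi_-\psi$. Then

$$
N=N_0+|\psi_1|^2,\qquad X\cdot\nu=N_0-|\psi_1|^2,\qquad \int\langle\mathcal D\psi,\psi\rangle=2\int\langle\mathcal D\psi_0,\psi_1\rangle .
$$

The fall-off conditions imply $H=2+O(\rho^{-\alpha})$ and $|\mathcal D\psi_0|\le C\rho^{1/2-\alpha}$. The vector $Y$ differs from its value at $\psi_0$ by at most $2|\psi_0||\psi_1|+|\psi_1|^2$. Since $N\ge N_0$, the estimates (2.13) apply, however large $\psi_1$ may be.

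It follows that the terms of (3.14) involving $\psi_1$ contribute at most

$$
\int_{S_\rho}\Big[-(8-o(1))|\psi_1|^2+C\rho^{1/2-\alpha}|\psi_1|\Big]\le C\rho^{3-2\alpha}\longrightarrow0 .
$$

Up to an error $o(1)$, the remaining terms integrate to

$$
\int_{S_\rho}\Big[2N_0(2-H)+(G(N_0)-4)N_0+2\gamma vK(\partial_x,\nu)\Big]-16\pi\phi(N_0)Q .
$$

By (2.13) and (3.2), we obtain

$$
\int_{S_\rho}Z\cdot\nu\le16\pi\gamma(M-vP_x)+\gamma mV-\frac{16\pi q}{r_+}Q+o(1). \tag{3.15}
$$

The error tends to zero as $\rho\to\infty$ and does not depend on $\psi$ or $\epsilon$.

Combine (3.13) and (3.15). Let $\epsilon\to0$, then $\epsilon_1,\delta\to0$, and finally $\rho\to\infty$. The right side of (3.15) is then at least $2\kappa A$. Division by $16\pi\gamma$ gives (3.3). $\square$

## 4. Penrose Inequality and Charged Kaigorodov Space

We now eliminate the parameters of the comparison wall. Introduce the densities

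$$
e=\frac{16\pi M}{V},\qquad p=\frac{16\pi|\vec P|}{V},\qquad \sigma=\frac{4\pi Q}{V},\qquad a=\frac AV,\qquad a_*=\max\Big(a,\frac{|\sigma|}{\sqrt3}\Big).
$$

Taking $q=0$ and $r_+\to0$ in (3.3), and then $|\vec v|\to1$, recovers $e\ge p$. We may therefore define

$$
\mathsf m=\tfrac14\Big(\sqrt{9e^2-8p^2}-e\Big),
$$

the nonnegative root of $\mathsf m(2\mathsf m+e)=e^2-p^2$.

**Corollary.** *Regular data with $a_*>0$ satisfy*

$$
\mathsf m\,(e+\mathsf m)^3\ \ge\ 27\Big(a_*^{3/2}+\frac{\sigma^2}{a_*^{1/2}}\Big)^4. \tag{4.1}
$$

*Every boosted wall with a horizon, extremal or not, gives equality.*

To prove this, put $m_0=a_*^{3/2}+\sigma^2a_*^{-1/2}$. Choose $\vec v$ along $\vec P$ with $3m_0\gamma^{1/2}v=p$. This is possible because the left side increases from $0$ to $\infty$ for $0\le v<1$. Take $r_+^2=a_*/\gamma$ and $q=\sigma/\gamma$. Then $q^2\le3r_+^4$ and $m=m_0\gamma^{-3/2}$.

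By (2.4), this wall has the momentum and charge of the data, and it has area $a_*V$. Subtracting (2.5) from (3.3) gives

$$
M-M_{\rm wall}\ge\tfrac14TV(a-a_*)=0,
$$

since either $a=a_*$ or $T=0$. For the wall, $\mathsf m=m$ and $e+\mathsf m=3m\gamma^2$, so the left side of (4.1) equals $27m_0^4$. That side increases with $e$ at fixed $p$, which proves the corollary.

For $p=0$ and $a\ge|\sigma|/\sqrt3$, inequality (4.1) is the toroidal Penrose inequality proposed in [11]. For $p\ne0$ it is strictly stronger. Minimizing its right side over the area gives a bound on the charges alone:

$$
\mathsf m\,(e+\mathsf m)^3\ge256\,\sigma^6. \tag{4.2}
$$

Conversely, suppose that $e>p$ and that (4.2) holds. Set $m=\mathsf m$, $\gamma^2=(e+\mathsf m)/3\mathsf m$ and $q=\sigma/\gamma$. Then (4.2) becomes $27m^4\ge256q^6$, which is the condition for (2.1) to have a horizon. **For $e>p$, the charges of regular data are therefore exactly the charges of boosted black walls.**

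Now consider the ultrarelativistic limit. Since $\mathsf m\le e/2$ and $\mathsf m\le2(e-p)$, inequalities (4.1) and (4.2) imply

$$
\sigma^6\le\frac{27}{1024}\,e^3(e-p),\qquad a^6\le\frac14\,e^3(e-p). \tag{4.3}
$$

The charged Kaigorodov space of [4] is obtained by sending $\gamma\to\infty$ with $m\gamma^2=\mu$ and $q\gamma=\mu_e$ fixed. With $x^\pm=x\pm t$, its metric is

$$
ds^2=r^2\Big[dx^+dx^-+\Big(\frac{\mu}{r^3}-\frac{\mu_e^2}{r^4}\Big)(dx^-)^2+dy^2\Big]+\frac{dr^2}{r^2}. \tag{4.4}
$$

For $\mu>0$ its charges are $e=p=3\mu$ and $\sigma=\mu_e$. They violate (4.3) whenever $\mu_e\ne0$.

Along the limit used in [4], $m^4/q^6$ tends to zero, so the walls lose their horizons at a finite boost. Inequality (4.3) shows that no other route through regular data avoids this. For any sequence of regular data with bounded $e$ and with $e-p\to0$, both the charge density and the area density tend to zero. This holds even if the data are inhomogeneous, radiating, or contain several black holes.

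When $\mu_e=0$, the neutral walls have horizons at every boost and do converge to (4.4). Thus **a member of the family (4.4) with $\mu>0$ has charges that are a limit of the charges of regular data if and only if it is uncharged.**

## 5. Conclusion

We have strengthened the first law of the charged CNH space to a global inequality. In four dimensions the boosted charged wall minimizes $M-\vec v\cdot\vec P-TS-\Phi Q$ among all regular maximal data, for every $|\vec v|<1$ and without symmetry assumptions. This gives the sharp Penrose inequality (4.1) with momentum and charge, and the exact range (4.2) of the conserved charges.

The result separates the two proposed infinite-momentum dualities. The neutral Kaigorodov space is a limit of regular thermal states, as suggested in [3]. The charged one is an exact solution, but it cannot describe a limit of states represented by regular Einstein–Maxwell data. The conjecture of [4] therefore fails in this form.

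The proof uses four spacetime dimensions, a maximal slice and the absence of charged matter. We have not shown that the wall is the only case of equality. It remains open whether (3.3) holds in higher dimensions or on non-maximal slices, and whether the additional fields of a larger gauged supergravity allow a charged ultrarelativistic limit with the asymptotics of (4.4).
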